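\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title{A Classification of Replica Symmetric\\ Optimization Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimization problems for which the replica symmetric ansatz is correct on all locally tree-like graphs and for all distributions of edge weights. A family of real valued local objective functions over a finite alphabet has this property if and only if it is of \emph{path type}, like matching, or of \emph{cut type}, like a ferromagnet. In the first case the limit of the optimum is the smallest, and in the second case the largest, value of the Bethe functional at a solution of the cavity equation. Every other family encodes the independent set problem on random regular graphs, and is NP-hard to approximate at arbitrarily large girth.

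We also prove that asymptotic essential uniqueness of the optimum, in the sense of Aldous, characterizes path type.
\end{abstract}

\section{Introduction and background}

\subsection{An example}
Give the edges of a large graph independent random lengths, and fix a set $B$ of permitted degrees. We look for a subgraph of minimum cost, where we pay for the lengths of its edges and also pay a penalty at each vertex whose degree is not in $B$. The sets $\{1\}$, $\{2\}$ and $\{1,2,3,\dots\}$ give the diluted matching, 2-factor and edge cover problems. For these three, J.~W\"astlund \cite{W} proved the replica symmetric prediction in the mean field model of pseudo-dimension $d\geq1$, and he asked how far such results extend to other problems.

Consider $B=\{1,3\}$ and $B=\{1,4\}$. In both cases one can write down a cavity equation, and nothing in the derivation tells us whether to trust it. We will see that for $\{1,3\}$ it gives the right answer in every pseudo-dimension $d>0$, and on every sequence of graphs that converges to a Galton--Watson tree. For $\{1,4\}$ there are two sequences of weighted graphs that converge to the same tree and have different optimal costs, so no calculation on the tree can be right for both.

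In this paper we locate the dividing line for arbitrary local objective functions.

\subsection{Background}
M.~M\'ezard and G.~Parisi \cite{MP} applied the replica symmetric ansatz to minimum matching in 1985. D.~Aldous \cite{A92,A01} proved their formula for $d=1$ by optimizing over invariant matchings of an infinite tree. He also showed that all nearly optimal matchings nearly coincide, a property called \emph{asymptotic essential uniqueness} (AEU). After \cite{W}, J.~Salez \cite{S15} proved uniqueness for the M\'ezard--Parisi equation when $d>1$, and J.~Larsson \cite{La} treated matching for $d<1$. Matchings in sparse graphs are studied in \cite{GNS,BLS} and, for general weights, in the recent papers \cite{ELMP,ELMP2,KL}. Salez \cite{S13} justified the cavity method for counting subgraphs under local constraints with a negative dependence property. For the random field Ising model, absence of replica symmetry breaking was proved by S.~Chatterjee \cite{Ch}. In contrast, the independence number of a random regular graph of large degree follows a formula with broken replica symmetry \cite{DSS}.

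These results concern particular problems or give sufficient conditions; see also \cite{DMS}. We give a condition that is necessary and sufficient, and that for a finite family can be decided by inspecting the local functions. It does not require the cavity recursion to be monotone. Unless ${\rm P}={\rm NP}$, the same condition characterizes efficient approximability on graphs of large girth. In this setting, therefore, the often suggested link between replica symmetry and computational tractability is an equivalence.

Several ideas come from earlier work. Comparing invariant solutions along alternating paths is due to Aldous \cite{A01}, and short augmenting paths were used in \cite{NO,EL} to show that the matching number is local. Over two letters, our functions of path type are a weighted form of delta-matroids; see \cite{BC,Mu,CCLV}. T.~Feder \cite{Fe} discovered that a Boolean relation which is not a delta-matroid can be used to copy a variable. When copying is free, V.~Kolmogorov and S.~\v Zivn\'y \cite{KZ} classified the complexity of problems with arbitrary unary weights by means of a graph on pairs of letters; see also \cite{TZ}. Section~\ref{S:gadgets} adapts these two arguments. Other debts are noted where they occur.

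The results are stated in Section~\ref{S:results}. Sections~\ref{S:path} and~\ref{S:cut} treat the two types, and Section~\ref{S:rest} proves the converse statements. In Section~\ref{S:degree} we return to the example.

\section{The classification}

\subsection{Problems and instances}
Let $Q$ be a finite alphabet containing the letter $0$. A \emph{problem} is a countable set $\Gamma$ of functions $f:Q^k\to\R$, where $k$ may depend on $f$. We assume that changing one argument changes the value by at most a constant $K$, common to all of $\Gamma$. We also assume that $\Gamma$ contains the zero function of one variable, so that graphs may have leaves.

An \emph{instance} $G$ is a finite multigraph $(V,E)$ with a function $f_v\in\Gamma$ at each vertex and a \emph{weight} $w_e:Q\to\R$ on each edge. The arguments of $f_v$, which we call \emph{slots}, are identified with the half-edges at $v$. A \emph{configuration} is an element $\sigma\in Q^E$, and $\sigma_v$ is its restriction to the slots of $v$. We put
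$$h_v(\sigma)=f_v(\sigma_v)+\frac12\sum_{e\ni v}w_e(\sigma_e),\qquad M(G)=\max_\sigma\sum_v h_v(\sigma).$$
Constraints are expressed by finite penalties, as in the diluted problems of \cite{W}. Spin systems and constraint satisfaction problems have this form too, since a variable that occurs in several terms can be represented by a vertex that penalizes disagreement among its edges.

A \emph{tilt} of $f$ is a function $\alpha\mapsto f(\alpha)+\sum_i y_i(\alpha_i)$, with arbitrary $y_i:Q\to\R$. Distance in $Q^k$ means Hamming distance.

\begin{Def}
A function is of \emph{path type} if, for each of its tilts, every point that is a maximum among the points within distance two is a global maximum. A problem is of path type if all its functions are.

A problem is of \emph{cut type} if $Q$ has a linear order in which all its functions are supermodular: $f(\alpha\vee\beta)+f(\alpha\wedge\beta)\geq f(\alpha)+f(\beta)$.
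\end{Def}

A \emph{fractional configuration} $x$ consists of a probability distribution $x_v$ for $\sigma_v$ at each vertex, such that the two ends of each edge $e$ give it the same marginal $x_e$. We write $h_v(x)$ for the mean of $h_v$ under $x_v$, and similarly for other functions. The maximum $M^*(G)$ of $\sum_vh_v(x)$ is the value of a linear program, the Bethe variational problem at zero temperature.

Let $G_n$ have $n$ vertices, where $n$ runs through some infinite set. We say that $G_n$ \emph{converges} to a random rooted tree $(T,o)$, with functions and weights, if two conditions hold. First, for each $r$, the ball of radius $r$ around a uniformly chosen vertex converges in distribution to the ball around $o$. Second, the quantity
$$\max|f_v|+\sum_{e\ni v}(1+\max|w_e|)$$
at a uniformly chosen vertex is uniformly integrable. We state our results for deterministic sequences. By passing to subsequences, they hold in probability for random instances that converge in probability.

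\subsection{The cavity equation and the main theorems}\label{S:results}
A \emph{model} over $\Gamma$ is a multitype random graph ensemble, specified as follows.
\begin{itemize}
\item There are countably many vertex labels $t$, with probabilities $\pi_t$ and functions $f_t$ that are tilts of members of $\Gamma$. The $f_t$ again satisfy a common bound $K$. The number of slots and $\max|f_t|$ have finite means.
\item Each slot of each label has one of finitely many colors, and there is an involution $c\mapsto\bar c$ of the colors. The mean number $\rho_c$ of slots of color $c$ satisfies $\rho_c=\rho_{\bar c}>0$.
\item Edges join slots of colors $c$ and $\bar c$. Their weights are independent, with an integrable law $\nu_c=\nu_{\bar c}$.
\end{itemize}
A \emph{random slot of color $c$} is chosen by giving probability $\pi_t/\rho_c$ to each such slot of the label $t$. In the \emph{tree of the model} the root has label distributed as $\pi$, and recursively each free slot of color $c$ is joined to a new vertex through a random slot of color $\bar c$. This is the limit of the configuration model, in which the slots of $n$ vertices are paired at random. Random regular graphs and sparse Erd\H os--R\'enyi graphs need only one color. The model is \emph{diffuse} if $w(a)-w(b)$ has no atoms under $\nu_c$, for all $c$ and all $a\neq b$.

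A \emph{message} is a function $m:Q\to\R$ with $m(0)=0$ and $\max m-\min m\leq K$. Let $\mu=(\mu_c)$ be a family of laws of messages. Given $t$, attach to each slot $i$ of color $c'$ independent variables $w_i\sim\nu_{c'}$ and $m_i\sim\mu_{\bar c'}$. The message sent through the slot $s$ is
\begin{equation}\label{cavity}
m(a)=\max_{\alpha:\,\alpha_s=a}\Big(f_t(\alpha)+\sum_{i\neq s}(w_i+m_i)(\alpha_i)\Big)-\text{constant}.
\end{equation}
Let $(R\mu)_c$ be its law when $(t,s)$ is a random slot of color $c$. The \emph{cavity equation} is $R\mu=\mu$, and a \emph{solution} will always mean a solution of this equation. Since $R$ is a continuous map of a compact convex set to itself, solutions exist by the Schauder--Tychonoff theorem. The replica symmetric prediction for $M(G_n)/n$ is the value at a solution of the \emph{Bethe functional}
$$\Phi(\mu)=\E\max_\alpha\Big(f_t(\alpha)+\sum_i(w_i+m_i)(\alpha_i)\Big)-\frac12\sum_c\rho_c\,\E\max_a\,(w+m+m')(a).$$
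Here $t\sim\pi$, and $w\sim\nu_c$, $m\sim\mu_c$, $m'\sim\mu_{\bar c}$ are independent.

\begin{Thm}\label{T:main}
For every problem $\Gamma$ the following are equivalent.
\begin{itemize}
\item[\rm(a)] $\Gamma$ is of path type or of cut type.
\item[\rm(b)] Every model over $\Gamma$ has a solution $\mu$ such that $M(G_n)/n\to\Phi(\mu)$ whenever $G_n$ converges to the tree of the model.
\item[\rm(c)] $M(G_n)/n$ converges whenever $G_n$ converges to a random tree.
\item[\rm(d)] For every $\epsilon>0$ there is a $g$ such that $M^*(G)-M(G)\leq\epsilon|E|$ for all instances of girth at least $g$.
\end{itemize}
If $\Gamma$ is finite and ${\rm P}\neq{\rm NP}$, they are also equivalent to
\begin{itemize}
\item[\rm(e)] For every $\epsilon>0$ there are a $g$ and a polynomial time algorithm that computes $M(G)$ within $\epsilon|V|$, for all instances with rational weights and girth at least $g$.
\end{itemize}
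\end{Thm}

The cavity equation can have several solutions. The next theorem says which one to use.

\begin{Thm}\label{T:formula}
Suppose that $G_n$ converges to the tree of a model over $\Gamma$. Then
$$\lim_{n\to\infty}\frac{M(G_n)}n=
\begin{cases}
\min\{\Phi(\mu):R\mu=\mu\}&\text{if $\Gamma$ is of path type,}\\
\max\{\Phi(\mu):R\mu=\mu\}&\text{if $\Gamma$ is of cut type.}
\end{cases}$$
\end{Thm}

A sequence of configurations is \emph{nearly optimal} if its value is $M(G_n)-o(n)$. A model has the \emph{AEU property} if, whenever $G_n$ converges to its tree, any two nearly optimal sequences differ on $o(n)$ edges.

\begin{Thm}\label{T:AEU}
A problem is of path type if and only if every diffuse model over it has the AEU property. Moreover, for a diffuse model of path type:
\begin{itemize}
\item[\rm(i)] All solutions have the same value of $\Phi$.
\item[\rm(ii)] Nearly optimal configurations converge locally to a configuration $\sigma^*$ that is a function of the weighted tree. For every solution, $\sigma^*_e$ is the letter that maximizes the sum of $w_e$ and the two messages on $e$.
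\item[\rm(iii)] If there is one color and $(w(a)-w(0))_{a\neq0}$ has full support, then the solution is unique, and each message is a function of the subtree it comes from.
\end{itemize}
\end{Thm}

\subsection{Invariant configurations}
We use some standard facts from \cite{AL}. A limit $(T,o)$ of finite instances is \emph{unimodular}, which means that it satisfies the mass transport principle
$$\E\sum_vF(T,o,v)=\E\sum_vF(T,v,o)$$
for nonnegative $F$, and hence for absolutely integrable $F$. What holds almost surely at the root holds almost surely at all vertices. A random configuration $\sigma$ is \emph{invariant} if $(T,o,\sigma)$ is unimodular, and its \emph{value} is $\E h_o(\sigma)$. It is a \emph{ground state} if almost surely it cannot be improved by changing finitely many letters.

A fractional configuration on $T$ is required to be a measurable function $x_v=x(T,v)$ of the rooted tree. We let $M^*(T)$ be the supremum of $\E h_o(x)$. If $\sigma$ is invariant, then the conditional law of $\sigma_o$ given $(T,o)$ defines a fractional configuration of the same value. Indeed, transporting mass $F(T,u,v)1_{\{\sigma_{uv}=a\}}$ along the edges, for arbitrary $F$, shows that the two marginals on an edge agree.

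Suppose that $G_n$ converges to $T$ and carries a configuration $\sigma_n$. Since $Q$ is finite, a subsequence converges locally to an invariant configuration $\sigma$, and by uniform integrability the values per vertex converge. If the $\sigma_n$ are optimal then $\sigma$ is a ground state, because a strict improvement within a ball persists under small changes of the weights. In particular, for every problem,
\begin{equation}\label{upper}
\limsup M(G_n)/n\leq M^*(T).
\end{equation}

\subsection{Messages on the tree}\label{S:messages}
Let $T$ be the tree of a model and $\mu$ a solution. Put independent messages with laws $\mu_c$ on the edges entering a ball around the root, and propagate them inwards by \eqref{cavity}. Since $R\mu=\mu$, the resulting laws are consistent as the ball grows. This defines all messages directed towards the root, and \eqref{cavity} then defines the others. We write $m_{v\to u}$ for the message from $v$ to $u$.

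Seen from an edge of given colors, the process consists of three independent parts: the weight of the edge, and the two subtrees with their messages directed towards the edge. This description is unchanged when the edge is reversed, so the tree with its messages is unimodular \cite[Proposition 2.2]{AL}. Define
\begin{align*}
b_v(\alpha)&=f_v(\alpha)+\sum_{e=uv}(w_e+m_{u\to v})(\alpha_e)-\text{constant},\\
b_e(a)&=(w_e+m_{u\to v}+m_{v\to u})(a)-\text{constant},
\end{align*}
with constants that make each maximum zero. By \eqref{cavity},
\begin{equation}\label{marginal}
b_e(a)=\max\{b_v(\alpha):\alpha_e=a\}\qquad(e\ni v).
\end{equation}
Directly from the definitions,
\begin{equation}\label{repar}
h_v(\alpha)=\phi_v+b_v(\alpha)-\frac12\sum_{e\ni v}b_e(\alpha_e)+\frac12\sum_{e=uv}(m_{v\to u}-m_{u\to v})(\alpha_e),
\end{equation}
where $\phi_v$ does not depend on $\alpha$ and $\E\phi_o=\Phi(\mu)$. By mass transport the last sum contributes nothing on average. Hence, for every fractional configuration, even one that depends on the messages,
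\begin{equation}\label{mean}
\E h_o(x)=\Phi(\mu)+\E\Big(b_o(x)-\frac12\sum_{e\ni o}b_e(x)\Big).
\end{equation}
The following is a version of a familiar property of max-product fixed points \cite{WF}.

\begin{Lemma}\label{L:star}
Suppose that the model is diffuse or of cut type. Let $\sigma^*_e$ be the maximizer of $b_e$, the largest one in case of a tie. Then $\sigma^*$ is an invariant ground state of value $\Phi(\mu)$. In particular $\Phi(\mu)\leq M^*(T)$.
\end{Lemma}

\begin{proof}
In the diffuse case $b_e$ has a unique maximizer, since $w_e$ is independent of the two messages on $e$. In the case of cut type the maximizers of $b_v$ form a lattice, and so there is a largest one. In both cases \eqref{marginal} shows that $b_v(\sigma^*_v)=0$, and \eqref{mean} gives the value.

Let $\tau$ differ from $\sigma^*$ only on edges of a finite subtree $U$. By \eqref{repar}, the gain from changing to $\tau$ is $\sum_{v\in U}b_v(\tau_v)-\sum_{e\in E(U)}b_e(\tau_e)$. We can assign the edges of $U$ to distinct endpoints, so by \eqref{marginal} the gain is at most zero.
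\end{proof}

Adding independent noise, uniform on $[-\epsilon,\epsilon]^Q$, to the weights makes any model diffuse and changes $M(G)$ by at most $\epsilon|E|$. Both $R$ and $\Phi$ are jointly continuous in $(\mu,\epsilon)$, and $\mu$ ranges over a compact set. Letting $\epsilon\to0$, we see that \emph{it suffices to prove statement {\rm(b)} for diffuse models}.

\section{Problems of path type}\label{S:path}

\subsection{Decomposition into paths}
The difference of two matchings consists of paths and cycles. For general functions of path type there is a fractional substitute for this fact.

\begin{Lemma}\label{L:decomp}
Let $f$ be of path type, let $\alpha\in Q^k$, and let $x$ be a distribution on $Q^k$ with marginals $x_i$. There are numbers $\lambda_\beta\geq0$, indexed by the points $\beta$ at distance one or two from $\alpha$, such that
\begin{equation}\label{flow}
\sum_{\beta:\,\beta_i=a}\lambda_\beta=x_i(a)\qquad\text{for all $i$ and all $a\neq\alpha_i$},
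\end{equation}
and such that for every tilt $h$ of $f$,
\begin{equation}\label{gain}
h(x)-h(\alpha)\leq\sum_\beta\lambda_\beta\,(h(\beta)-h(\alpha)).
\end{equation}
\end{Lemma}

\begin{proof}
Under \eqref{flow}, tilting changes both sides of \eqref{gain} equally, so we take $h=f$. Maximize the right hand side subject to \eqref{flow}. This linear program is feasible, using only the points at distance one, and it is bounded. By duality its value is $\sum_{i,a}z_i(a)x_i(a)$ for some $z$ such that $z_i(\alpha_i)=0$ and
$$f(\beta)-f(\alpha)\leq\sum_iz_i(\beta_i)$$
whenever $\dist(\alpha,\beta)\leq2$. Since $f$ is of path type, this inequality holds for all $\beta$. Averaging it with respect to $x$ gives \eqref{gain}.
\end{proof}

\begin{Prop}\label{P:paths}
Let $\Gamma$ be of path type and $\ell\geq1$. Consider a unimodular tree, or a finite instance of girth greater than $\ell$ with a uniformly chosen root. If $\sigma$ is an invariant ground state and $x$ is a fractional configuration, then
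$$\E h_o(x)\leq\E h_o(\sigma)+\frac{2K}{\ell}\,\E\deg(o).$$
\end{Prop}

\begin{proof}
At each vertex $v$ apply Lemma~\ref{L:decomp} to $\sigma_v$ and $x_v$, choosing $\lambda^v$ by a fixed measurable rule.

A \emph{move} consists of a directed path $v_0,\dots,v_r$ with edges $e_1,\dots,e_r$, where $r\geq1$, of letters $a_i\neq\sigma_{e_i}$ with $x_{e_i}(a_i)>0$, and of a numbering of the edges by consecutive increasing integers from $\{1,\dots,\ell\}$. Writing the letters $a_i$ on the path changes $\sigma_{v_i}$ to a point $\beta_i$ at distance one or two. The \emph{mass} of the move is
$$\frac1{2\ell}\,\prod_{i=0}^r\lambda^{v_i}_{\beta_i}\Big/\prod_{i=1}^rx_{e_i}(a_i),$$
with two exceptions. If $e_1$ has number $1$, the factor for $v_0$ is replaced by $x_{e_1}(a_1)$. If $e_r$ has number $\ell$, the factor for $v_r$ is replaced by $x_{e_r}(a_r)$.

Fix a directed edge $e$ together with its letter $a$ and its number. The product of the factors that come after $e$, summed over all ways of finishing the move, is $x_e(a)$. This holds by definition if the number is $\ell$, and follows from \eqref{flow} by downward induction otherwise. Here the girth assumption ensures that no continuation revisits a vertex. The same is true of the factors that come before $e$.

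Now sum over directions and numbers. The moves that change $\sigma_v$ to a given $\beta$ have total mass $(1-1/\ell)\lambda^v_\beta$ if $\beta$ is at distance two. If $\beta$ is obtained by writing $a$ on the single edge $e$, their total mass is $(1-1/\ell)\lambda^v_\beta+x_e(a)/\ell$.

Let $A_v$ be the sum, over the moves through $v$, of the mass times the change in $h_v$. Writing $\sigma^{e\to a}$ for $\sigma$ with the letter on $e$ replaced by $a$, we get
$$A_v=\Big(1-\frac1\ell\Big)\sum_\beta\lambda^v_\beta\,(h_v(\beta)-h_v(\sigma))+\frac1\ell\sum_{e\ni v}\sum_ax_e(a)\,(h_v(\sigma^{e\to a})-h_v(\sigma)).$$
The first sum is at least $h_v(x)-h_v(\sigma)$. The second differs from $h_v(x)-h_v(\sigma)$ by at most $2K\deg(v)$, since the weights contribute equally to both. Therefore
$$A_v\geq h_v(x)-h_v(\sigma)-2K\deg(v)/\ell.$$

Finally, let $v$ distribute each term of $A_v$ equally among the vertices of the corresponding move. This transport is absolutely integrable. What a vertex receives from a move is a nonnegative multiple of the total gain of that move, which is at most zero since $\sigma$ is a ground state. Hence $\E A_o\leq0$.
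\end{proof}

For a finite instance of girth at least $g\geq2$ we obtain
$$M^*(G)-M(G)\leq\frac{4K|E|}{g-1},$$
which is statement (d). On a tree we can let $\ell\to\infty$, and conclude that \emph{every invariant ground state has value $M^*(T)$}. This applies to all subsequential limits of optimal configurations. Hence $M(G_n)/n\to M^*(T)$, which is (c).

\subsection{The value of a solution}
For a diffuse model, Lemma~\ref{L:star} now gives $\Phi(\mu)=M^*(T)$ for every solution. This proves (b), as well as part (i) of Theorem~\ref{T:AEU}.

Next consider an arbitrary model, a solution $\mu$ and a fractional configuration $x$. At a vertex $v$, choose a maximizer $\alpha$ of $b_v$. Then $b_e(\alpha_e)=0$ for all $e\ni v$. Since $b_v$ is a tilt of $f_v$ up to a constant, Lemma~\ref{L:decomp} gives
\begin{equation}\label{slack}
b_v(x)-\frac12\sum_{e\ni v}b_e(x)\leq\sum_\beta\lambda_\beta\Big[b_v(\beta)-\frac12\sum_{e:\,\beta_e\neq\alpha_e}b_e(\beta_e)\Big].
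\end{equation}
The inner sum has at most two terms, and $b_v(\beta)\leq b_e(\beta_e)\leq0$ by \eqref{marginal}. So each bracket is at most zero, and \eqref{mean} shows that $M^*(T)\leq\Phi(\mu)$. Together with (b), this proves Theorem~\ref{T:formula} for path type.

\subsection{Uniqueness of the optimum}
Fix a diffuse model of path type and a solution. A \emph{line} is a configuration $\tau$ that differs from $\sigma^*$ exactly on a doubly infinite path, and satisfies $b_v(\tau_v)=b_e(\tau_e)$ for every edge $e$ of the path and both its endpoints $v$.

The next proof varies one weight on an infinite path. It resembles an argument of Newman and Stein \cite{NS} about domain walls in spin glasses.

\begin{Lemma}\label{L:lines}
Almost surely there is no line.
\end{Lemma}

\begin{proof}
Almost surely every maximum in \eqref{cavity} is attained at a single point, since two competitors differ on an edge whose weight is independent of the other terms. Given an edge $e$ and a letter $a$, write $a$ on $e$ and extend outwards using these maximizers. The resulting configuration $\sigma^{e,a}$ depends only on the two subtrees of $e$ and their messages directed towards $e$, and not on $w_e$.

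We have $\sigma^*=\sigma^{e,\sigma^*_e}$. By \eqref{marginal}, a line $\tau$ whose path contains $e$ equals $\sigma^{e,\tau_e}$. In particular each edge lies on fewer than $|Q|$ lines.

Orient the path of a line, with edges $e_j=v_jv_{j+1}$ for $j\in\mathbb Z$. Put
$$u_j=\tfrac12(m_{v_j\to v_{j+1}}-m_{v_{j+1}\to v_j}),\qquad Z_j=u_j(\tau_{e_j})-u_j(\sigma^*_{e_j}).$$
Then $|Z_j|\leq K$. The $b$-terms of \eqref{repar} cancel along a line, so
$$g_j:=h_{v_j}(\tau)-h_{v_j}(\sigma^*)=Z_j-Z_{j-1}.$$

Almost surely, on every oriented line, $Z_j$ has the same upper limit at $+\infty$ and at $-\infty$. Otherwise there is a rational $z$ such that, with positive probability, some oriented line has a first or a last index with $Z_j>z$. Let every vertex of such a line send unit mass to the vertex with that index. The expected mass sent is finite and the expected mass received is infinite, which is impossible. It follows that
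$$\limsup_{k\to\infty}\sum_{j=1}^kg_j+\liminf_{k\to\infty}\sum_{j=1-k}^0g_j=0.$$

Let $e=e_0$ be an edge at the root, and let $a=\sigma^*_e$ and $a'=\tau_e$. The left hand side has the form $w_e(a')-w_e(a)+Y_{a,a'}$, where $Y_{a,a'}$ is computed from $\sigma^{e,a}$, $\sigma^{e,a'}$, the vertex functions and the weights of the other edges. For fixed $a\neq a'$ it is independent of $w_e$. Since the model is diffuse, the equation holds with probability zero.
\end{proof}

\begin{Prop}\label{P:unique}
If $x$ is a fractional configuration of value $M^*(T)$, then almost surely $x_v$ is the point mass at $\sigma^*_v$ for every $v$.
\end{Prop}

\begin{proof}
Since $M^*(T)=\Phi(\mu)$, equation \eqref{mean} shows that almost surely, at every vertex, each bracket in \eqref{slack} with $\lambda_\beta>0$ is zero. Here $\alpha=\sigma^*_v$. If $\beta$ differs from $\alpha$ on a single edge $e$, the bracket is at most $b_e(\beta_e)/2<0$. Thus $\beta$ differs from $\alpha$ on two edges $e$ and $e'$, and $b_v(\beta)=b_e(\beta_e)=b_{e'}(\beta_{e'})$.

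Suppose that $x_e(a)>0$ for some $a\neq\sigma^*_e$. By \eqref{flow}, at each endpoint of $e$ there is such a $\beta$ with $\beta_e=a$, and it satisfies $x_{e'}(\beta_{e'})>0$. Continuing in both directions we construct a line, contrary to Lemma~\ref{L:lines}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:AEU} for path type]
There is an optimal $x$, namely the conditional law of $\sigma^*$. By Proposition~\ref{P:unique}, $\sigma^*$ is therefore a function of the weighted tree, and it is the same function for all solutions. Every subsequential limit of nearly optimal configurations has an optimal conditional law, and so equals $\sigma^*$. This proves (ii). Applied to a joint limit of two nearly optimal sequences, it proves the AEU property.

For (iii), take two solutions, possibly equal. On each of the two subtrees of an edge $e$, sample their message processes independently given the subtree. Denote the messages arriving at $e$ by $m_1,m_2$ for the first solution and $m_1',m_2'$ for the second. Almost surely $w_e+m_1+m_2$ and $w_e+m_1'+m_2'$ have the same maximizer. If $m_1+m_2\neq m_1'+m_2'$, then the maximizers differ for a nonempty open set of weights. By independence and full support we conclude that $m_1-m_1'=-(m_2-m_2')$. The two differences are independent and identically distributed, so both are constant, and the constant is zero. Hence the solutions coincide. Since conditionally independent copies of a message agree, the message is a function of its subtree.
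\end{proof}

\section{Problems of cut type}\label{S:cut}
Here we take $Q=\{0,1,\dots,q\}$, ordered so that the functions are supermodular. We use two elementary facts \cite{To}. A function on $Q^k$ is supermodular if and only if its increments in each variable are increasing in the other variables. Also, maximizing over some of the variables preserves supermodularity.

\subsection{Rounding}
Among distributions on $Q^k$ with given marginals, the mean of a supermodular function is maximized by the quantile coupling. To recall why, choose among the maximizers one for which the mean of $(\sum_i\alpha_i)^2$ is largest. Its support is a chain, since otherwise we could move mass from two incomparable points to their meet and join.

Given a fractional configuration $x$ and $u\in(0,1)$, let $\sigma^u_e$ be the $u$-quantile of $x_e$. Then $\int_0^1h_v(\sigma^u)\dd u\geq h_v(x)$ at every vertex. On finite instances this gives the classical identity $M(G)=M^*(G)$, and hence (d).

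On a unimodular tree, it shows that $M^*(T)$ is approached by configurations $\sigma$ that are functions of the tree. Such a configuration can be transferred to $G_n$. Approximate the point mass at $\sigma_o$ in $L^1$ by a distribution that depends continuously on a ball of bounded radius. Let each vertex of $G_n$ propose letters according to this rule, and let each edge accept the proposal of one of its ends. On $T$, the probability that the root or a neighbor deviates from $\sigma$ tends to zero as the approximation improves. By local convergence and uniform integrability, $\liminf M(G_n)/n\geq\E h_o(\sigma)$. With \eqref{upper} we get $M(G_n)/n\to M^*(T)$, which is (c).

\subsection{A solution that attains the optimum}
By Lemma~\ref{L:star}, $\Phi(\mu)\leq M^*(T)$ for all solutions. Thus (b) and Theorem~\ref{T:formula} for cut type follow from the next proposition and the remark ending Section~\ref{S:messages}.

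\begin{Prop}\label{P:attain}
A diffuse model of cut type has a solution with $\Phi(\mu)=M^*(T)$.
\end{Prop}

We extract the solution from a finite random graph with many cavities, as in \cite{CP}. Correlations are controlled by monotonicity, in the spirit of \cite{Ch}.

Take $n$ vertices with deterministic labels whose frequencies converge to $\pi$, with convergence also of the means of $\max|f_t|$ and of the number of slots. Pair the slots uniformly at random, respecting the colors, but leave $L_c$ slots of each color $c$ unpaired, where $L_c\to\infty$ and $L_c=o(n)$. Give the edges independent weights. The unpaired slots are called \emph{cavities}. Choose $p$ uniformly in $[1/3,2/3]$, and independently \emph{pin} each cavity to the letter $q$ with probability $p$ and to $0$ otherwise. Call the result $G$. The cavities affect the optimum by $o(n)$, so its expectation is $nM^*(T)+o(n)$.

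For a cavity $j$, let $m_j(a)$ be the optimum when the pin at $j$ is replaced by $a$, normalized by $m_j(0)=0$. Let $\mu^G_c$ be the empirical law of these messages over the cavities of color $c$.

\begin{Lemma}\label{L:additive}
Fix $r$, and choose distinct cavities $j_1,\dots,j_r$ of prescribed colors uniformly at random. Let $W(a_1,\dots,a_r)$ be the optimum when their pins are replaced by $a_1,\dots,a_r$. Then, in probability,
$$W(a_1,\dots,a_r)-W(0,\dots,0)-\sum_sm_{j_s}(a_s)\to0.$$
\end{Lemma}

\begin{proof}
The optimum is a supermodular function of the pins. Hence $m_i(q)$ is an increasing function of the other pins, with values in $[-K,K]$. Let $D_{ij}\geq0$ be its increase when the pin at $j$ goes from $0$ to $q$. For a fixed weighted graph, $\frac{\rm d}{{\rm d}p}\E_pm_i(q)=\sum_{j\neq i}\E_pD_{ij}$. Averaging over $p$ gives $\sum_{j\neq i}\E D_{ij}\leq6K$.

Therefore $\E D_{ij}\to0$ when $i$ and $j$ are two of the chosen cavities. This remains true if the chosen pins are set to any prescribed pattern of $0$ and $q$, since each pattern has conditional probability at least $3^{-r}$. By telescoping, $m_{j_1}(q)$ changes by $o(1)$ in mean when the pins at $j_2,\dots,j_r$ go from all $0$ to all $q$.

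Now $m_{j_1}(q)$ is the sum over $a$ of the increments $W(a+1,\cdot)-W(a,\cdot)$, and each increment is increasing in the remaining arguments. So each increment is constant up to $o(1)$ as these arguments range over $Q^{r-1}$, and it is within $o(1)$ of $m_{j_1}(a+1)-m_{j_1}(a)$. The same holds for the other coordinates.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:attain}]
Pass to a subsequence along which $\mu^G$ converges in distribution to a random $\mu$.

Choose a uniform cavity $i$ of color $c$, and condition on its being slot $s$ of a vertex $v$ with label $t$. With probability tending to one, $v$ has no loop and no other cavity. Remove $v$, and pin the slots that were joined to it, using the same $p$. The resulting $G'$ is a random instance of the same kind, independent of the weights on the removed edges. Given $G'$, the new cavities are uniformly chosen cavities of prescribed colors.

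By Lemma~\ref{L:additive} for $G'$, the message $m_i$ is within $o(1)$ of the result of applying \eqref{cavity} to the messages of $G'$ at the new cavities. These are asymptotically independent samples from $\mu^{G'}$. Apply the lemma also to the new cavities together with one uniformly chosen old cavity. It shows that the message at the old cavity is the same in $G$ and $G'$, up to $o(1)$. Thus the distance between $\mu^G$ and $\mu^{G'}$ tends to zero in probability.

The frequency of $(t,s)$ among the cavities of color $c$ converges in probability to $\pi_t/\rho_c$, so $(t,s)$ is asymptotically independent of $\mu^G$. On the other hand, the law of $m_i$ given $G$ is exactly $\mu^G_c$. For continuous functions $F$ and $\psi$, we have now computed the limit of $\E F(\mu^G)\psi(m_i)$ in two ways:
$$\E\Big(F(\mu)\int\psi\dd\mu_c\Big)=\E\Big(F(\mu)\int\psi\dd(R\mu)_c\Big).$$
Hence $R\mu=\mu$ almost surely.

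Next remove a uniformly chosen vertex $v$ instead. By the same reasoning, the letters at $v$ in an optimal configuration of $G$ maximize $f_v(\alpha)+\sum_i(w_i+m_i)(\alpha_i)$ up to $o(1)$, where the $m_i$ are asymptotically independent samples from $\mu$. In the limit the maximizer is unique, since the model is diffuse, and it is distributed like $\sigma^*_o$ jointly with the label and the weights. By Lemma~\ref{L:star} and uniform integrability, the expectation of $h_v$ at the optimum tends to $\E\Phi(\mu)$. It also tends to $M^*(T)$. As $\Phi(\mu)\leq M^*(T)$, equality holds almost surely.
\end{proof}

We have shown that (a) implies (b), (c) and (d). For finite $\Gamma$, (e) follows from (d) by solving the linear program, after rounding the values of the functions to rationals.

\section{The remaining problems}\label{S:rest}

\subsection{Branching and frustration}\label{S:gadgets}

\begin{Lemma}\label{L:two}
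A function fails to be of path type if and only if some tilt of it has exactly two maximizers, at distance at least three.
\end{Lemma}

\begin{proof}
Given two such maximizers, a small tilt in favor of one makes the other a maximum within distance two that is not global.

Conversely, let $\alpha$ be such a point for a tilt $h$. Consider the ratios $(h(\beta)-h(\alpha))/\dist(\alpha,\beta)$ for $\beta\neq\alpha$. The largest is positive, while those with $\dist(\alpha,\beta)\leq2$ are not. Different $\beta$ give different affine functions of the tilt. So after a small generic tilt, the largest ratio $r$ is attained at a single $\beta$, which is at distance at least three. The tilt $h-r\dist(\alpha,\cdot)$ is maximized exactly at $\alpha$ and $\beta$.
\end{proof}

A \emph{gadget} is a finite tree whose vertices carry tilts of members of $\Gamma$, and in which some slots, the \emph{terminals}, are left free. Maximizing over the inner edges gives a function of the terminals, which we consider up to an additive constant. We can tilt this function, and we can join two gadgets at one terminal of each. By attaching a leaf we can maximize over a terminal, or fix its letter if the leaf is strongly tilted. Tilts can be moved to the edge weights, so a graph assembled from gadgets is an instance of $\Gamma$.

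In what follows a \emph{pair} is an ordered pair of distinct letters. We say that $(a,b)$ and $(a',b')$ are \emph{linked} if some gadget with two terminals is maximized exactly at $(a,a')$ and $(b,b')$. This relation is symmetric, it is preserved by reversing both pairs, and joining gadgets shows that it is transitive.

Let $F$ be obtained from a member of $\Gamma$ by fixing all but two arguments, taken in either order, and put
$$D_F(a,b;a',b')=F(a,a')+F(b,b')-F(a,b')-F(b,a').$$
The pair $(a,b)$ is \emph{active} if this is nonzero for some $F$, $a'$ and $b'$.

\begin{Lemma}\label{L:reverse}
Suppose that $\Gamma$ is not of cut type. Then every pair that is linked to some pair is linked to its own reverse.
\end{Lemma}

\begin{proof}
If $D_F(a,b;a',b')>0$, then $(a,b)$ and $(a',b')$ are linked. Indeed, we can tilt $F$ so that $F(a,a')=F(b,b')$ and $F(a,b')=F(b,a')$, while all other letters are heavily penalized. If $(a,b)$ is not active, then replacing $a$ by $b$ in any given slot changes the function by a constant. The same is then true at a terminal of a gadget, so $(a,b)$ is not linked to anything. Thus linkage is an equivalence relation on the active pairs.

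We claim that, if we disregard orientation, there is only one class. For a third letter $z$ we have
\begin{equation}\label{additive}
D_F(a,b;\cdot)=D_F(a,z;\cdot)+D_F(z,b;\cdot).
\end{equation}
Hence in a triangle of letters, every active side is in the same class as another side. As there are only three sides, all the active ones are in the same class. This handles active pairs with a common letter. If $\{a,b\}$ and $\{a',b'\}$ are active and disjoint, then by \eqref{additive} one of $\{a,a'\}$ and $\{b,a'\}$ is active, and it meets both. The claim follows.

If the lemma fails, there are therefore exactly two classes of ordered pairs, each the reverse of the other. Call one of them positive. Then $D_F(a,b;a',b')\geq0$ whenever both pairs are positive. The positive pairs contain no directed cycle: for fixed $F$ and positive $(a',b')$, the values of $D_F$ around such a cycle would be nonnegative with sum zero, so no pair in the cycle would be active. Hence there is a linear order with $a<b$ for all positive $(a,b)$. In this order $D_F(a,b;a',b')\geq0$ whenever $a<b$ and $a'<b'$. This says that $\Gamma$ is of cut type, a contradiction.
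\end{proof}

\subsection{Simulating a spin system}
Assume from now on that $\Gamma$ is not of path type, and fix $\Delta\geq3$. Lemma~\ref{L:two} gives a gadget with three terminals and exactly two maximizers $(a_1,a_2,a_3)$ and $(b_1,b_2,b_3)$, where $a_i\neq b_i$. Maximizing over one terminal shows that the pairs $(a_i,b_i)$ are linked. Rename $a_1,b_1$ as $0,1$. After attaching links, the two maximizers are $000$ and $111$. By joining copies we get a gadget $A$ with $\Delta$ terminals that is maximized exactly at $0\cdots0$ and $1\cdots1$. Let $\gamma>0$ be the gap to its next largest value. On the edges where we join gadgets below, we exclude letters other than $0$ and $1$ by large penalties.

Up to a tilt, a function on $\{0,1\}^2$ has the form $Jxy$, and we call $J$ its \emph{coupling}. A link from $(0,1)$ to itself has positive coupling. If $\Gamma$ is not of cut type either, Lemma~\ref{L:reverse} also provides a negative coupling. Join gadgets with couplings $J_1>0$ and $J_2\neq0$, with a tilt $y$ on the middle edge. The result has coupling
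$$(J_1+J_2+y)^++y^+-(J_1+y)^+-(J_2+y)^+.$$
This is continuous in $y$, vanishes for large $y$, and has the sign of $J_2$ at $y=-(J_1+J_2)/2$. So for some $0<\eta<\gamma/\Delta$ there is a gadget with function $\kappa\eta xy$. We can always take $\kappa=1$, and we can take $\kappa=-1$ if $\Gamma$ is of neither type.

Let $H$ be a $\Delta$-regular graph on $N$ vertices. Replace each vertex by $A$ and each edge by the last gadget, and add the tilt $\eta\lambda x$ at the first terminal of each copy of $A$, where $|\lambda|\leq\Delta$. Call this instance $\widehat H$. Its size is a fixed multiple of $N$, and its girth is at least that of $H$.

Let $x_u$ be the letter at the first terminal of the copy of $A$ at $u$. If the terminals of that copy disagree, then setting them all to $x_u$ gains at least $\gamma$ and loses at most $\Delta\eta$. Hence the best value for given $x\in\{0,1\}^{V(H)}$ is
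\begin{equation}\label{simulate}
CN+\eta\Big(\lambda\sum_ux_u+\kappa\sum_{uv\in E(H)}x_ux_v\Big),
\end{equation}
where $C$ does not depend on $H$.

There is a corresponding model. Its labels are the vertices of the two gadgets, and each inner edge has its own two colors. The terminals of $A$ have a color $c$, those of the edge gadget have color $\bar c$, and the weights are zero. Suppose that we number the terminals at each vertex of $H$, and orient the edge gadgets, independently at random. Then $\widehat H$ converges in probability to the tree of this model whenever $H$ converges to the $\Delta$-regular tree.

\subsection{Breaking of replica symmetry}
Suppose that $\Gamma$ is of neither type, and take $\kappa=-1$ and $\lambda=1$. The maximum of the parenthesis in \eqref{simulate} is then the independence number $\operatorname{ind}(H)$, so
$$M(\widehat H)=CN+\eta\operatorname{ind}(H).$$
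In particular, when $H$ is a uniformly random regular graph and $\Delta$ is large, the limit of the optimum is given by the formula of \cite{DSS}, which has one step of replica symmetry breaking.

For our theorem we need only the first moment bound $\operatorname{ind}(H)\leq N/4$, valid with high probability for large $\Delta$ \cite{Bo}. A random bipartite $\Delta$-regular graph has the same local limit and independence number $N/2$. Thus (b) fails, and by interleaving the two sequences we see that (c) fails. The gap survives the addition of small noise, so (b) fails also for a diffuse model.

A random regular graph has girth at least $g$ with probability bounded away from zero \cite{Bo}. So there are graphs of arbitrarily large girth with $\operatorname{ind}(H)\leq N/4$. Give equal probability to the two constant states of each copy of $A$, and to the states $01$ and $10$ of each edge gadget, with the inner edges filled in optimally. This is a fractional configuration of value $CN+\eta N/2$, and hence (d) fails.

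\subsection{Hardness at large girth}
Still assuming that $\Gamma$ is of neither type, take $\kappa=-1$ and $\lambda=\Delta/2$. The parenthesis in \eqref{simulate} is now half the number of edges cut by $x$. Let $\operatorname{mc}(H)$ be the largest fraction of the edges in a cut. The weights of the gadgets can be rounded to rationals with arbitrarily small error per vertex. So the following lemma disproves (e), unless ${\rm P}={\rm NP}$, and completes the proof of Theorem~\ref{T:main}. Its proof is a standard product construction.

\begin{Lemma}
There are $\Delta$ and $\delta>0$ such that, for every $g$, it is NP-hard to compute $\operatorname{mc}$ within $\delta$ on $\Delta$-regular graphs of girth at least $g$.
\end{Lemma}

\begin{proof}
There is a $\delta>0$ such that computing $\operatorname{mc}$ within $2\delta$ is NP-hard on cubic graphs \cite{BK}. Choose $D\geq3$ with $3\sqrt D\leq\delta D$, and take five independent random $D$-regular graphs $R_1,\dots,R_5$ on a large set $S$ of even size. With high probability their nontrivial eigenvalues are at most $\delta D$ in absolute value \cite{Fr}. By the usual Poisson limit for short cycles, their union is simple and has girth at least $g$ with probability bounded away from zero. Fix an outcome with both properties. It depends on $g$ but not on the input.

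Given a cubic graph $H$, color its edges properly with five colors. Define $H'$ on $V(H)\times S$ by joining $(u,i)$ to $(v,j)$ when $uv$ is an edge of some color $c$ and $ij\in R_c$. This graph is regular of degree $\Delta=3D$. Its projection to the union of the $R_c$ is locally injective, so its girth is at least $g$.

Clearly $\operatorname{mc}(H')\geq\operatorname{mc}(H)$. Conversely, suppose that one side of a cut has density $p_u$ in $\{u\}\times S$. By the expander mixing lemma, the fraction of the edges above $uv$ that are cut is at most $p_u(1-p_v)+p_v(1-p_u)+\delta$. Rounding the $p_u$ independently gives $\operatorname{mc}(H')\leq\operatorname{mc}(H)+\delta$.
\end{proof}

\subsection{Coexistence}
To finish the proof of Theorem~\ref{T:AEU}, assume only that $\Gamma$ is not of path type. Take $\kappa=1$ and $\lambda=s-\Delta/2$ with $s\in[-1,1]$. The parenthesis in \eqref{simulate} becomes
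$$sN\bar x-\tfrac12\#\{\text{edges cut by $x$}\},$$
where $\bar x$ is the average of the $x_u$. Let $H$ be a random regular graph. With high probability every $x$ with $1/3\leq\bar x\leq2/3$ cuts at least a fixed positive fraction of the edges. Add small independent noise to make the model diffuse, and fix a sequence of outcomes that converges to the tree and has this expansion property.

If the noise is small enough, then no optimal configuration has $1/3\leq\bar x\leq2/3$, for any $s$. Moreover, optimal configurations have $\bar x<1/3$ at $s=-1$ and $\bar x>2/3$ at $s=1$. The sets of $s$ for which an optimum of either kind exists are closed and cover $[-1,1]$, so they have a common point $s_N$. Pass to a subsequence with $s_N\to s$. The two optimal configurations at $s_N$ are nearly optimal at $s$, and they differ on at least $N/3$ edges. The model with parameter $s$ therefore lacks the AEU property.

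\section{Degree constraints and the mean field model}\label{S:degree}
Let $B$ be a nonempty set of nonnegative integers, let $\theta>0$, and put
$$\varphi(j)=-\frac\theta2\min_{b\in B}|j-b|.$$
Let $\Gamma_B$ consist of the functions $\varphi(\alpha_1+\dots+\alpha_k)$ on $\{0,1\}^k$ for all $k$, together with the zero function of one variable. We say that $B$ has a \emph{long gap} if two consecutive elements of $B$ differ by at least three.

\begin{Prop}\label{P:gap}
If $B$ has no long gap, then $\Gamma_B$ is of path type. Otherwise it is of neither type.
\end{Prop}

\begin{proof}
Suppose that there is no long gap, and let $\alpha$ be a maximum within distance two after adding $\sum y_i\alpha_i$. By considering swaps we see that $\alpha$ selects the $j$ largest $y_i$, for some $j$. The sum $S_i$ of the $i$ largest is concave in $i$. We show that $\varphi(i)+S_i\leq\varphi(j)+S_j$ for $i\geq j+3$; the case $i\leq j-3$ is symmetric.

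If $j\notin B$, or if $j$ is the largest element of $B$, then no later increment of $\varphi$ exceeds $\varphi(j+1)-\varphi(j)$. The same is then true of $\varphi+S$, whose first increment is at most zero. Otherwise $j\in B$ and one of $j+1$ and $j+2$ is in $B$. Then $S_{j+1}\leq S_j$ or $S_{j+2}\leq S_j$. By concavity $S_i\leq S_j$, while $\varphi(i)\leq0=\varphi(j)$.

Now let $b$ and $b'\geq b+3$ be consecutive in $B$. Take $k=b'$ and force $b$ of the letters to be $1$ by a tilt. There are then exactly two maximizers, at distance $b'-b$, so $\Gamma_B$ is not of path type. Since $\varphi(b'-1)+\varphi(b'+1)<2\varphi(b')$, it is not of cut type.
\end{proof}

This is the same gap condition as in the theory of general factors of Lov\'asz \cite{Lo} and Cornu\'ejols \cite{Co}.

In the mean field model of pseudo-dimension $d$, the edges of $K_n$ have independent lengths $l$, with $l^d$ exponential of mean $n$. The diluted $B$-factor problem is to minimize the total length of a subgraph plus the penalties $-\varphi(\deg v)$. Let $L_n$ be the total length of the edges in the optimum.

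The messages are now real numbers $X=m(1)$. Let $l_i$ be the points of a Poisson process of rate $dl^{d-1}$ on $[0,\theta]$, let $X_i$ be independent copies of $X$, and let $S_j$ be the sum of the $j$ largest of the numbers $X_i-l_i$. The cavity equation reads
\begin{equation}\label{factor}
X\overset{\rm d}=\max_j\,(\varphi(j+1)+S_j)-\max_j\,(\varphi(j)+S_j).
\end{equation}

\begin{Thm}
Suppose that $B$ has no long gap, and let $d>0$ and $\theta>0$. Then \eqref{factor} has a solution. If $X$ and $X'$ are independent copies of any solution, then
$$\frac{L_n}n\overset{\rm p}\to\frac d2\int_0^\theta l^d\,P(X+X'>l)\dd l.$$
Moreover the optimum is asymptotically essentially unique.
\end{Thm}

\begin{proof}
Removing an edge increases the penalties by at most $\theta$. So edges longer than $\theta$ are not used in the optimum. For each $\epsilon>0$, a nearly optimal subgraph uses $o(n)$ edges longer than $\theta+\epsilon$, and only $O(\epsilon n)$ edges have length in $[\theta,\theta+\epsilon]$. We may therefore discard the edges longer than $\theta$.

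The remaining graph converges in probability to the tree of a diffuse model with one color, Poisson$(\theta^d)$ degrees, and weights $w(0)=0$, $w(1)=-l$. Apply Proposition~\ref{P:gap} and Theorem~\ref{T:AEU}. By part (ii), an edge of length $l$ is used in the limit precisely when $X+X'>l$.
\end{proof}

\section{Concluding remarks}
Path type is not limited to functions of the degree. It includes the $M^\natural$-concave functions, also known as gross substitutes valuations, by their local optimality theorem \cite{Mu}. For instance, each vertex may carry the weighted rank function of an arbitrary matroid on its edges. Cut type includes the random field Ising model on graphs of bounded degree: put the spin $\alpha_0=\pm1$ and its field on a pendant edge, and use the function $J\alpha_0(\alpha_1+\dots+\alpha_k)$ with $J>0$. Theorem~\ref{T:formula} gives its ground state energy for every integrable law of the field.

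The classification concerns validity for all ensembles. A problem of neither type can still be replica symmetric in a particular ensemble, as happens for weighted independent sets at low density \cite{GNS}. We make no claim about, say, $B=\{1,4\}$ in the mean field model itself.

We have also kept the penalties finite. Passing to exact constraints requires repairing a small density of defects at small cost. For matchings and tours this step is carried out in \cite{W}, but in general it depends on the ensemble. Finally, all our results are at zero temperature. We do not know which families of local functions have the Bethe free energy on all locally tree-like graphs at positive temperature.

\end{document}
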